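\documentclass[12pt,a4paper,reqno]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\dR}{\mathbb{R}}
\newcommand{\dH}{\mathbb{H}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\Var}{\mathbf{Var}}
\newcommand{\Cov}{\mathbf{Cov}}
\newcommand{\Ent}{\mathbf{Ent}}
\newcommand{\KL}{\mathbf{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\ka}{\kappa}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\title{Spectral gap and logarithmic Sobolev inequalities\\
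for conservative spin systems\\ under merely bounded perturbations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider $n$ real spins with Hamiltonian $V_1(x_1)+\cdots+V_n(x_n)$, conditioned on $x_1+\cdots+x_n=M$. Suppose that $V_i=U_i+F_i$, where $U_i''\geq\rho>0$ and $F_i$ is measurable with oscillation at most $b$. We prove a logarithmic Sobolev inequality with constant
$$2e^{Cb}/\rho,$$
where $C$ is universal. This removes from the theorem of Menz and Otto both the bound on the derivative of the perturbation and the assumption of identical potentials. The constant is optimal up to the value of $C$, and weak interactions may be added. We also prove a converse, which answers Varadhan's question on uniform spectral gaps by a necessary and sufficient condition among bounded perturbations of semi-convex potentials. The proofs rest on a pinning process which erases the perturbation, and use no local central limit theorem.
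\end{abstract}

\section*{Introduction}

For a probability measure $Q$ on a Euclidean space, we write $\E_Q$ and $\Var_Q$ for the mean and the variance, and $\Ent_Q(g):=\E_Q(g\log g)-\E_Q(g)\log\E_Q(g)$. Let $\cP(Q)$ and $\cL(Q)$ be the best constants in the Poincar\'e and logarithmic Sobolev inequalities
$$
\Var_Q(f)\leq\cP\,\E_Q(|\nabla f|^2),\qquad \Ent_Q(f^2)\leq\cL\,\E_Q(|\nabla f|^2).
$$
Test functions $f$ are always $\mathcal C^1$ and bounded, with bounded gradient. One has $2\cP\leq\cL$. If $Q$ has density $e^{-U-F}$ with $\mathrm{Hess}\,U\geq\rho>0$ and $\osc F:=\sup F-\inf F\leq b$, the criteria of Bakry-\'Emery and Holley-Stroock give
\begin{equation}\label{eq:behs}
\cP(Q)\leq e^b/\rho,\qquad \cL(Q)\leq 2e^b/\rho,
\end{equation}
and these bounds pass to products of such measures. We refer to \cite{ABC} for these facts, and for the classical results of Herbst, Muckenhoupt and Rothaus used below.

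Our subject is what remains of \eqref{eq:behs} when a product measure is conditioned on the sum of its coordinates. Let $n\geq2$, $M\in\dR$, and let $V_1,\ldots,V_n:\dR\to\dR$ be Borel functions. On the hyperplane $\dH_M:=\{x\in\dR^n:\ x_1+\cdots+x_n=M\}$, consider the probability measure
\begin{equation}\label{eq:mu}
d\mu_M(x):=Z^{-1}\exp\Bigl(-\sum_{i=1}^nV_i(x_i)\Bigr)\,dx_1\cdots dx_{n-1},
\end{equation}
whenever $Z<\infty$. We write $\mu_{n,M}$ when all the $V_i$ are equal to the same $V$. The gradient along $\dH_M$ of $f:\dR^n\to\dR$ satisfies
$$
|\nabla f|^2=\min_{c\in\dR}\sum_{i=1}^n(\partial_if-c)^2=\frac1n\sum_{i<j}(\partial_if-\partial_jf)^2 .
$$
Taking $c=0$, one sees that inequalities for $\mu_M$ imply those for the Glauber dynamics of $(x_1,\ldots,x_{n-1})$ studied by Chafa\"{\i} \cite{Cha}. The path counting argument recalled in \cite{Cha} turns them into inequalities for the Kawasaki dynamics on $\{1,\ldots,L\}^d$, at the cost of the diffusive factor $c_dL^2$.

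Applied directly to $\mu_M$, the bounds \eqref{eq:behs} produce a factor $e^{nb}$. Varadhan \cite{Var} asked for which $V$ the constant $\cP(\mu_{n,M})$ is bounded in $n$ and $M$. For $V(u)=u^2/2+F(u)$ with $F$, $F'$ and $F''$ bounded, Landim, Panizo and Yau \cite{LPY} proved both inequalities in the Kawasaki form, and Chafa\"{\i} \cite{Cha} proved them in the Glauber form, the bound on $F''$ being needed there only for $\cL$. Another proof was given in \cite{GOVW}. Caputo \cite{Cap} obtained the spectral gap for a class of super-quadratic potentials. To our knowledge, the strongest result is that of Menz and Otto \cite{MO}: $\cL(\mu_{n,M})$ is bounded if $V=U+F$ with $\inf U''>0$ and with both $F$ and $F'$ bounded. They leave open the case of site-dependent potentials \cite[Remark 2.8]{MO}, and ask whether weak interactions can be added. Interactions and linear external fields are treated in \cite{Men,KM} for perturbed quadratic potentials, and in \cite{BM} when $V''$ is bounded and has a small negative part. The constants in all these works depend on derivatives of $F$, so that no approximation argument reaches a merely bounded $F$.

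Two elementary propositions show what one may hope for. Call $V$ \emph{roughly semi-convex} if, for some $K\geq0$, the function $V(u)+Ku^2/2$ is the sum of a convex function and of a bounded Borel function. This holds for instance as soon as $V''$ is bounded below.

\begin{prop}[A necessary condition]\label{pr:nec}
Let $V$ be roughly semi-convex. Assume that $\mu_{2,M}$ is defined for every $M$ and that $\sup_M\Var_{\mu_{2,M}}(x_1)<\infty$. Then $V=U+F$, where $F$ is bounded and $U(u)-\rho u^2/2$ is convex for some $\rho>0$.
\end{prop}

\begin{prop}[Two examples]\label{pr:ex}\leavevmode
\begin{enumerate}
\item[(a)] If $V(u)=u^2/2+b\one_{[-1,1]}(u)$, then $\cP(\mu_{2,0})\geq e^{2b}/3$.
\item[(b)] There are a locally bounded $V$ and $c>0$ such that $\sup_M\cP(\mu_{2,M})<\infty$, while $\sup_M\cP(\mu_{n,M})\geq c\,(5/4)^n$ for every $n$.
\end{enumerate}
\end{prop}

The natural hypothesis is thus the boundedness of $F$ alone, and the best possible constant is exponential in $\osc F$. Our main result provides both.

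\begin{thm}\label{th:main}
There is a universal constant $C$ with the following property. Let $n\geq2$, $M\in\dR$ and $V_i=U_i+F_i$, where $U_i(u)-\rho_iu^2/2$ is convex for some $\rho_i>0$, and $F_i$ is a Borel function with $\osc F_i\leq b$. Put
$$
\Gamma(f):=\min_{c\in\dR}\sum_{i=1}^n\rho_i^{-1}(\partial_if-c)^2 .
$$
Then, for every test function $f$,
\begin{align}
\Var_{\mu_M}(f)&\leq e^{Cb}\,\E_{\mu_M}(\Gamma(f)),\label{in:p}\\
\Ent_{\mu_M}(f^2)&\leq 2e^{Cb}\,\E_{\mu_M}(\Gamma(f)).\label{in:ls}
\end{align}
In particular, $\cP(\mu_M)\leq e^{Cb}/\rho$ and $\cL(\mu_M)\leq2e^{Cb}/\rho$ with $\rho:=\min_i\rho_i$.
\end{thm}

For $b=0$ these are exactly the Bakry-\'Emery constants, and Proposition \ref{pr:ex} shows that $C\geq2$. Arbitrary external fields are included in the $U_i$. By rescaling the coordinates, the last assertion extends to any constraint $\sum a_ix_i=M$ with non-zero $a_i$. Together with Proposition \ref{pr:nec}, the theorem gives at once the following characterisation, in which (i)--(iii) include the requirement that the measures be defined.

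\begin{cor}\label{co:var}
For a roughly semi-convex $V$, the following are equivalent:
\begin{enumerate}
\item[(i)] $\sup_{n,M}\cL(\mu_{n,M})<\infty$;
\item[(ii)] $\sup_{n,M}\cP(\mu_{n,M})<\infty$;
\item[(iii)] $\sup_M\Var_{\mu_{2,M}}(x_1)<\infty$;
\item[(iv)] $V=U+F$ with $F$ bounded and $U(u)-\rho u^2/2$ convex for some $\rho>0$.
\end{enumerate}
\end{cor}

Since the theorem is uniform in the external field, an argument of Bauerschmidt and Bodineau \cite{BB} also answers the question of \cite{MO} on weak interactions.

\begin{cor}\label{co:int}
In the setting of Theorem \ref{th:main}, let $J$ be a symmetric matrix of operator norm $\veps<\rho e^{-Cb}/3$. The probability measure $Q$ proportional to $e^{\langle x,Jx\rangle/2}\mu_M$ satisfies $\cL(Q)\leq2/(\rho e^{-Cb}-3\veps)$.
\end{cor}

The paper is organised as follows. Section \ref{se:props} contains the proofs of the two propositions. In Section \ref{se:prelims} we freeze the spins at random times, with rates depending on their values, so that the $F_i$ disappear from the law of the remaining spins. This reduces the theorem to estimates on one spin marginals. The process is a localization scheme in the sense of Chen and Eldan \cite{CE}, akin to the field dynamics of \cite{CFYZ}, and it replaces the Lu-Yau decomposition \cite{LY} used in \cite{LPY,Cha}. The estimates which it requires are versions, with error terms, of spectral and entropic independence \cite{AJKPV}. They are proved in Section \ref{se:p} for the variance and in Section \ref{se:ls} for the entropy. The first one uses a parametrisation of $\dH_M$ by quantiles, borrowed from conditional simulation in statistics \cite{LT}. Section \ref{se:int} contains the proof of Corollary \ref{co:int}.

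Two questions remain. We do not determine the best $C$, and in particular we do not know whether the constants are $O(e^{2b}/\rho)$. Nor do we characterise the uniform spectral gap outside the roughly semi-convex class. Proposition \ref{pr:ex} shows that it is then no longer equivalent to the uniform gap for two spins.

\section{Proof of Propositions \ref{pr:nec} and \ref{pr:ex}}\label{se:props}

\begin{proof}[Proof of Proposition \ref{pr:nec}]
By rough semi-convexity, for each $\ell$ there is $K_\ell<\infty$ such that, on any interval of length at most $\ell$, $V$ exceeds its chord by at most $K_\ell$. Put $\psi_a(t):=V(a+t)+V(a-t)-2V(a)$. The hypothesis says that $\int t^2e^{-\psi_a}\leq P\int e^{-\psi_a}<\infty$ for some $P$ and all $a$. Splitting the last integral at $|t|=t_0:=\sqrt{2P}$, we get
\begin{equation}\label{in:nec}
\int t^2e^{-\psi_a(t)}\,dt\leq2P\int_{-t_0}^{t_0}e^{-\psi_a(t)}\,dt\leq4Pt_0\,e^{2K_{2t_0}}.
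\end{equation}
Choose $L$ such that $\frac23e^{-3}L^3$ exceeds the right hand side, and let $W(u):=V(u)-u^2/(2L^2)$. On intervals of length at most $2L$, $W$ exceeds its chord by at most $K':=K_{2L}+1/2$.

Consider a longer interval $[p,q]$. Let $\vphi$ be $W$ minus its chord on $[p,q]$, let $\bar\vphi:=\sup_{[p,q]}\vphi\in[0,\infty)$, and pick $a$ with $\vphi(a)\geq\bar\vphi-1$. If $[a-L,a+L]\subset[p,q]$, then $\psi_a\leq3$ on $[-L,L]$, which contradicts \eqref{in:nec}. Thus $a$ is within distance $L$ of an endpoint, say $p$. Using the chord on $[p,p+2L]$, we find $\bar\vphi-1\leq\vphi(a)\leq\bar\vphi/2+K'$. Hence $W$ exceeds each of its chords by at most $2K'+2$. It is therefore within this distance of its convex envelope, which proves the result with $\rho=L^{-2}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{pr:ex}]
(a) The density of $x_1$ is proportional to $e^{-t^2-2b\one_{[-1,1]}(t)}$. Smooth approximations of $f=\max(-1,\min(x_1,1))$ give
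$$
\cP(\mu_{2,0})\geq2e^{2b}\int_1^\infty e^{-t^2}dt\Big/\int_0^1e^{-t^2}dt\geq e^{2b}/3 .
$$

(b) Let $e^{-V(u)}:=e^{-u^2/2}(1+\zeta(u))$, where $\zeta(u):=\sum_{k\geq1}4^k\one_{\{|u-4^k|\leq4^{-k}/2\}}$ is a sum of spikes of unit mass. Below, $C$ and $c$ denote positive numerical constants. Under $\mu_{2,2a}$, the variable $x_1-a$ has an even density proportional to
$$p(t):=e^{-t^2}(1+\zeta(a+t))(1+\zeta(a-t)).$$
By Muckenhoupt's criterion, it suffices to bound $\int_0^tp^{-1}\int_t^\infty p$ uniformly in $t>0$ and $a$. We have $\int_0^tp^{-1}\leq\int_0^te^{u^2}du\leq C\min(t,1/t)e^{t^2}$, and $\zeta$ has mass at most $1$ on unit intervals. The quantity to be bounded is thus at most
$$
C+C\int_0^\infty\min(u,1/u)\,\zeta(a+u)\zeta(a-u)\,du .
$$
If $a-u$ and $a+u$ lie in spikes $j\leq k$, then $|2a-4^j-4^k|\leq1/4$, so that $a$ determines $(j,k)$. Moreover $u\leq4^{-j}$ if $j=k$, and $u\geq4^j$ if $j<k$. The last integral is therefore at most $4^{-j}4^j=1$.

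Now fix $n$, take $M=n4^k$ with $k$ large, and subtract $4^k$ from each spin. The measure becomes proportional to $e^{-|x|^2/2}\prod_i(1+\zeta(4^k+x_i))\,dx_1\cdots dx_{n-1}$ on $\dH_0$. Let $Z_0$, $Z_1$, $Z_2$ be the masses which the latter gives to $\{|x|\leq1\}$, $\{1<|x|<2\}$, $\{|x|\geq2\}$. Expand the product into $2^n$ terms. The term with $n$ factors $\zeta$ shows that $Z_0\to\infty$ as $k\to\infty$. The term with none shows that $Z_2\geq c(2\pi)^{n/2}/\sqrt n$. For large $k$, a term with $n-j$ factors $\zeta$ contributes nothing to $Z_1$ if $j\leq1$, and otherwise at most the volume of a ball of radius $2$ in $\dR^{j-1}$. Thus $Z_1\leq C2^n$. A function $f$ equal to $0$ on $\{|x|\leq1\}$ and to $1$ on $\{|x|\geq2\}$, with $|\nabla f|\leq2$, gives $\cP(\mu_{n,M})\geq\min(Z_0,Z_2)/(8Z_1)$. We conclude since $\sqrt{2\pi}/2>5/4$.
\end{proof}

\section{Preliminaries to the proof of Theorem \ref{th:main}}\label{se:prelims}

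From now on, $X\lesssim Y$ means that $X\leq Ce^{Cb}Y$ for some universal $C$. Convolving $U_i$ and $F_i$ with an even mollifier preserves the hypotheses of the theorem, and the conclusions pass to the limit by dominated convergence. We may therefore assume that $U_i$ and $F_i$ are smooth. Let $\cM_b$ be the class of all measures \eqref{eq:mu} obtained from such smooth potentials, for arbitrary $n\geq2$, $M$ and $(\rho_i)$. For $\mu\in\cM_b$ we put $\cE_\mu(f):=\E_\mu(\Gamma(f))$.

The first lemma treats variance and entropy together. Let either
$$
\Phi(u)=u^2,\quad g=f,\quad\gamma=1,\qquad\text{or}\qquad\Phi(u)=u\log u,\quad g=f^2,\quad\gamma=2,
$$
and put $\Ent^\Phi_\mu(g):=\E_\mu(\Phi(g))-\Phi(\E_\mu(g))$.

\begin{lem}[Pinning Lemma]\label{le:pin}
Let $K,\alpha,\delta\geq0$. Assume that for every $\mu\in\cM_b$ and every test function $f$,
\begin{equation}\label{in:pinhyp}
\sum_{i}\Ent^\Phi_\mu\bigl(\E_\mu(g\,|\,x_i)\bigr)\leq K\,\Ent^\Phi_\mu(g)+\alpha\,\cE_\mu(f)+\delta\,\E_\mu(f^2).
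\end{equation}
Then, for every $\mu\in\cM_b$ and every test function $f$,
$$
\Ent^\Phi_\mu(g)\leq e^{Kb}\bigl((\gamma+\alpha b)\,\cE_\mu(f)+\delta b\,\E_\mu(f^2)\bigr).
$$
\end{lem}

\begin{proof}
In the case of the entropy, we may assume that $\inf g>0$, by replacing $f$ with $\sqrt{f^2+\veps}$. Let $\omega_i:=\sup F_i-F_i(x_i)\in[0,b]$. Draw $x$ from $\mu$, and then pin each site $i$ at an independent exponential time of rate $\omega_i$. Given $x$, the set $A_t$ of sites still free at time $t\in[0,1]$ equals $A$ with probability
$$
p_t^A:=w_t^A\prod_{i\notin A}(1-e^{-t\omega_i}),\qquad\text{where}\quad w_t^A:=\prod_{i\in A}e^{-t\omega_i}.
$$
Let $\mu^{(t)}$ be the conditional law of the free spins, given $A_t$ and the values of the pinned spins. If $|A_t|\leq1$, it is a Dirac mass. Otherwise it is of the form \eqref{eq:mu} with potentials $U_i+(1-t)F_i$, $i\in A_t$, and so belongs to $\cM_b$. The form $\Gamma$ of the free sites is at most that of the whole system. On $\{A_t=A\}$, the mean of $g$ under $\mu^{(t)}$ is
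$$
g_t^A:=\E_\mu(gw_t^A\,|\,x_{A^c})\big/\E_\mu(w_t^A\,|\,x_{A^c}),
$$
and $\E_{\mu^{(t)}}(g\,|\,x_i)=g_t^{A\setminus i}$ for $i\in A$.

Let $\beta(u,v):=\Phi(u)-\Phi(v)-\Phi'(v)(u-v)\geq0$, and
$$
h(t):=\E\bigl(\Ent^\Phi_{\mu^{(t)}}(g)\bigr)=\sum_A\E_\mu\bigl(p_t^A\,\beta(g,g_t^A)\bigr).
$$
The integrands are smooth in $t$, with bounded derivatives. By definition, $w_t^A(g-g_t^A)$ is orthogonal to the functions of $x_{A^c}$. Hence the derivative of $g_t^A$ does not contribute to $h'$. Since $\partial_tp_t^A=-\sum_{i\in A}\omega_ip_t^A+\sum_{i\notin A}\omega_ip_t^{A\cup i}$, we obtain
\begin{align*}
-h'(t)&=\sum_A\sum_{i\in A}\E_\mu\Bigl(\omega_ip_t^A\bigl(\beta(g,g_t^A)-\beta(g,g_t^{A\setminus i})\bigr)\Bigr)\\
&=\sum_A\sum_{i\in A}\E_\mu\bigl(\omega_ip_t^A\,\beta(g_t^{A\setminus i},g_t^A)\bigr)
\leq b\,\E\Bigl(\sum_{i\in A_t}\Ent^\Phi_{\mu^{(t)}}\bigl(\E_{\mu^{(t)}}(g\,|\,x_i)\bigr)\Bigr).
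\end{align*}
The second equality uses the same orthogonality for $A\setminus i$. By \eqref{in:pinhyp} applied to $\mu^{(t)}$, we have $-h'\leq b(Kh+N)$ with $N:=\alpha\cE_\mu(f)+\delta\E_\mu(f^2)$. Thus $h(0)\leq e^{Kb}(h(1)+bN)$. Finally $h(0)=\Ent_\mu^\Phi(g)$, while the potentials of $\mu^{(1)}$ are the $U_i$. The Bakry-\'Emery criterion, for the Euclidean structure $\sum\rho_iv_i^2$, gives $h(1)\leq\gamma\,\cE_\mu(f)$.
\end{proof}

To get a bound $e^{Cb}$ we need \eqref{in:pinhyp} with a \emph{universal} $K$, whereas $\alpha,\delta\lesssim1$ is enough. We shall compare $\mu$ with a product measure. The next lemma replaces the local central limit theorem. Its constant does not depend on the number of factors, and its proof is a variant of the classical reflection principle.

\begin{lem}\label{le:conv}
Let $m_i=e^{-U_i-F_i}$, $1\leq i\leq k$, be positive continuous probability densities on $\dR$, with $U_i$ convex and $\osc F_i\leq b$. Then $G:=m_1*\cdots*m_k$ satisfies
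\begin{equation}\label{in:four}
G(u)G(v)\leq e^{2b}\,G(u')G(v')\quad\text{if } u\leq u'\leq v'\leq v\text{ and }u+v=u'+v'.
\end{equation}
Moreover, $G=e^{-U-F}$ with $U$ convex and $\osc F\leq2b$.
\end{lem}

\begin{proof}
For $z\in\dR^k$, let $w_i(d):=m_i(\frac{z_i-d}2)\,m_i(\frac{z_i+d}2)$ and $p_z:=w_1*\cdots*w_k$. Passing to sums and differences of the integration variables gives
$$
G(u)G(v)=2^{1-k}\int_{z_1+\cdots+z_k=u+v}p_z(v-u)\,dz_1\cdots dz_{k-1}.
$$
It thus suffices to show that $p_z(d)\leq e^{2b}p_z(d')$ for $0\leq d'\leq d$. Each $w_i$ is even and has this property, by convexity of $U_i$. Put $a_0:=(d-d')/2$ and $a_k:=(d+d')/2$. Then $p_z(d')$ and $p_z(d)$ are the total weights of the $k$-step paths from $a_0$ to $a_k$ and to $-a_k$ respectively, the $i$-th step having weight $w_i$. Fix the absolute values $a_1,\ldots,a_{k-1}$ of the intermediate positions and sum over their signs. This gives
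$$
p_z(d')\pm p_z(d)=\int_{\dR_+^{k-1}}\prod_{i=1}^k\bigl(w_i(a_i-a_{i-1})\pm w_i(a_i+a_{i-1})\bigr)\,da_1\cdots da_{k-1}.
$$
The ratio of the $i$-th factor with sign $-$ to the one with sign $+$ lies in $[-\tanh b,1]$, and this interval is stable under multiplication. Hence $p_z(d')-p_z(d)\geq-(p_z(d')+p_z(d))\tanh b$, which is the required bound.

The function $-\log G$ is finite and continuous. Let $\vphi$ be this function minus its chord on an interval $[u,v]$. Let $a$ be a maximum point of $\vphi$ on $[u,v]$, say with $a\leq(u+v)/2$. By \eqref{in:four}, $2\vphi(a)\leq\vphi(u)+\vphi(2a-u)+2b\leq\vphi(a)+2b$. Thus $\vphi\leq2b$, and $-\log G$ exceeds its convex envelope by at most $2b$.
\end{proof}

\begin{lem}\label{le:1d}
There is $1\leq\ka\lesssim1$ such that every centred probability density $p=e^{-U-F}$ on $\dR$ with variance $\sigma^2$, $U$ convex and $\osc F\leq2b$ satisfies
$$
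p(u)\leq\frac\ka\sigma\,e^{-|u|/(\ka\sigma)}\quad\text{for all }u,\qquad p(u)\geq\frac1{\ka\sigma}\quad\text{for }|u|\leq\frac\sigma\ka .
$$
\end{lem}

\begin{proof}
The log-concave probability density $q$ proportional to $e^{-U}$ satisfies $e^{-2b}\leq p/q\leq e^{2b}$. Its mean $a$ and standard deviation $\sigma'$ thus satisfy $|a|\lesssim\sigma$ and $\sigma\lesssim\sigma'\lesssim\sigma$. It is classical that $q(u)\leq(C/\sigma')e^{-|u-a|/(C\sigma')}$ with $C$ universal, see \cite[Section 5]{LV}. With $\ell:=\max(C\sigma',|a|)$, the exponential is at most $e^{1-|u|/\ell}$, which gives the upper bound.

Next, $\int_0^\infty up=\frac12\int|u|p\geq1/(8\|p\|_\infty)\gtrsim\sigma$. Each of the ranges $[0,\sigma/L]$ and $[L\sigma,\infty)$ contributes at most $\sigma/L$ to this integral. For a suitable $L\lesssim1$, there is therefore $u_+\in[\sigma/L,L\sigma]$ with $p(u_+)\gtrsim1/\sigma$. There is a similar point $u_-\leq-\sigma/L$, and $p\geq e^{-2b}\min(p(u_-),p(u_+))$ on $[u_-,u_+]$ by convexity of $U$.
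\end{proof}

We now fix a normalisation for $\mu\in\cM_b$. Adding constants and a common linear function $-\la u$ to the $U_i$ does not change $\mu$. As $\la$ runs over $\dR$, so does the sum of the means of the probability densities proportional to $e^{\la u-V_i(u)}$. Choosing this sum equal to $M$ and translating each coordinate, we may assume that
$$
M=0\quad\text{and each } m_i:=e^{-V_i}\text{ is a centred probability density.}
$$
Let $s_i^2$ be the variance of $m_i$ and $s^2:=\sum_is_i^2$. Let $G_A$ be the convolution of the $m_i$, $i\in A$, and $G:=G_{\{1,\ldots,n\}}$. By Lemma \ref{le:conv}, Lemma \ref{le:1d} applies to every $G_A$. For a proper subset $A$, the density of $x_A$ under $\mu$ is
\begin{equation}\label{eq:marg}
\mu_A(x_A)=m_A(x_A)\,\frac{G_{A^c}(-\sum_{i\in A}x_i)}{G(0)},\qquad\text{where}\quad m_A(x_A):=\prod_{i\in A}m_i(x_i).
\end{equation}
We write $\mu_i$ for $\mu_{\{i\}}$. Call a set $B$ of sites \emph{light} if $\sum_{i\in B}s_i^2\leq s^2/2$. If the sites are numbered so that $s_1\geq s_2\geq\cdots$, the even sites form a light set, and so do the odd sites other than $1$. Thus
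\begin{equation}\label{eq:part}
\text{the sites can be partitioned into a singleton and two light sets.}
\end{equation}
Finally, put $r:=s/(2\ka)$, $I_0:=[-r,r]$, $I_+:=(r,\infty)$ and $I_-:=(-\infty,-r)$. We denote the relative entropy by $\KL(\cdot\,|\,\cdot)$.

\begin{lem}[Comparison Lemma]\label{le:comp}
There is $1\leq\ka_1\lesssim1$ such that, for every light set $B$:
\begin{enumerate}
\item[(i)] $\mu_A\leq\ka_1m_A$ for $A\subset B$, and $m_i\leq\ka_1\mu_i$ on $I_0$ for $i\in B$;
\item[(ii)] if $A\subset B$ and the $x_i$, $i\in A$, have the same sign, then $\mu_A(x_A)\leq\prod_{i\in A}\ka_1\mu_i(x_i)$;
\item[(iii)] with $\chi_i^2:=\int_{I_0}(m_i-\mu_i)^2/\mu_i$, one has $\sum_{i\in B}\bigl(\chi_i^2+m_i(I_0^c)+\mu_i(I_0^c)\bigr)\leq\ka_1$.
\end{enumerate}
\end{lem}

\begin{proof}
For $A\subset B$, possibly empty, the variance of $G_{A^c}$ lies in $[s^2/2,s^2]$. Hence
\begin{equation}\label{in:G}
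G_{A^c}\lesssim1/s\ \text{ on }\dR,\qquad G_{A^c}\gtrsim1/s\ \text{ on }I_0 ,
\end{equation}
and (i) follows from \eqref{eq:marg}.

For (ii), let $A\neq\emptyset$ and $H:=G_{A^c}$. By \eqref{in:four}, $H(u+v)H(0)\leq e^{2b}H(u)H(v)$ when $u$ and $v$ have the same sign. Therefore
$$
\frac{\mu_A(x_A)}{m_A(x_A)}\leq\frac{H(0)}{G(0)}\prod_{i\in A}\frac{e^{2b}H(-x_i)}{H(0)} .
$$
By \eqref{eq:marg} and \eqref{in:G}, it remains to see that $H(u)\lesssim G_{\{i\}^c}(u)$ for $i\in A$ and, say, $u\geq0$. We have $G_{\{i\}^c}(u)=\E(H(u-Y))$, where $Y$ has density $G_{A\setminus i}$, or $Y=0$ if $A=\{i\}$. By Lemma \ref{le:1d}, the event $\{0\leq Y\leq r\}$ has probability at least $1/(2\ka^2)$. On this event $u-Y\in[-r,u]$, so that Lemma \ref{le:conv} and \eqref{in:G} give $H(u-Y)\geq e^{-2b}\min(H(-r),H(u))\gtrsim H(u)$.

For (iii), Chebyshev's inequality gives $\sum_Bm_i(I_0^c)\leq s^2/r^2\lesssim1$, and (i) transfers this bound to the $\mu_i$. By (i) again, $\chi_i^2\lesssim\int(\sqrt{m_i}-\sqrt{\mu_i})^2\leq\KL(\mu_i|m_i)$. Since $m_B$ is a product, $\sum_B\KL(\mu_i|m_i)\leq\KL(\mu_B|m_B)\lesssim1$.
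\end{proof}

\section{Derivation of the Poincar\'e inequality}\label{se:p}

Inequality \eqref{in:p} follows from the Pinning Lemma and from Lemma \ref{le:var} below.

\begin{proof}[Proof of \eqref{in:p}]
By Lemma \ref{le:var}, \eqref{in:pinhyp} holds for the variance with $K=145$, $\delta=0$ and $\alpha=C_0e^{C_0b}$, where $C_0$ is universal. Lemma \ref{le:pin} gives the constant $e^{145b}(1+C_0be^{C_0b})\leq e^{(145+2C_0)b}$.
\end{proof}

\begin{lem}\label{le:var}
There is $\alpha\lesssim1$ such that, for every $\mu\in\cM_b$ and every test function $f$,
$$
\sum_{i=1}^n\Var_\mu\bigl(\E_\mu(f\,|\,x_i)\bigr)\leq145\,\Var_\mu(f)+\alpha\,\cE_\mu(f).
$$
\end{lem}

The Comparison Lemma alone would give a factor $Ce^{Cb}$ in front of the variance. To make this factor universal, we use the following weak form of the Poincar\'e inequality, proved at the end of the section.

\begin{lem}\label{le:weak}
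For every $\mu\in\cM_b$ and every test function $f$, there is $c\in\dR$ such that
$\E_\mu(|f-c|^{1/3})\lesssim\cE_\mu(f)^{1/6}$.
\end{lem}

\begin{proof}[Proof of Lemma \ref{le:var}]
Norms are those of $L^2(\mu)$. Let $B$ be light, and put
$$
h_i:=\E_\mu(f\,|\,x_i)-\E_\mu(f),\qquad W:=\sum_{i\in B}h_i(x_i),\qquad\Sigma:=\sum_{i\in B}\|h_i\|^2 .
$$
The singleton in \eqref{eq:part} contributes at most $\Var_\mu(f)$. It therefore suffices to prove that $\Sigma\leq72\,\Var_\mu(f)+\alpha'\cE_\mu(f)$ with $\alpha'\lesssim1$.

For $*\in\{0,+,-\}$, let $h_i^*:=h_i\one_{I_*}$ and $Z_*:=\sum_{i\neq j\in B}h_i^*(x_i)h_j^*(x_j)$. Then
$$
W^2\leq3\sum_{i\in B}h_i^2+3(Z_0+Z_++Z_-).
$$
We claim that $\|Z_*\|\lesssim\Sigma$. For any numbers $k_i$, with sums over distinct indices,
\begin{equation}\label{eq:exp}
\Bigl(\sum_{i,j}k_ik_j\Bigr)^2=2\sum_{i,j}k_i^2k_j^2+4\sum_{i,j,l}k_i^2k_jk_l+\sum_{i,j,l,p}k_ik_jk_lk_p .
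\end{equation}
If the $k_i$ are independent random variables, the mean of \eqref{eq:exp} is at most $2(a+d^2)^2$, where $a:=\sum\E(k_i^2)$ and $d:=\sum|\E(k_i)|$.

For $Z_0$, Lemma \ref{le:comp}(i) lets us replace $\mu_B$ by $m_B$ in $\E_\mu(Z_0^2)$, and it gives $a\lesssim\Sigma$ for $k_i=h_i^0$. Since $h_i$ is centred under $\mu_i$,
$$
\Bigl|\int_{I_0}h_im_i\Bigr|\leq\Bigl|\int_{I_0}h_i(m_i-\mu_i)\Bigr|+\Bigl|\int_{I_0^c}h_i\mu_i\Bigr|\leq\|h_i\|\bigl(\chi_i+\mu_i(I_0^c)^{1/2}\bigr).
$$
Thus $d^2\lesssim\Sigma$ by Lemma \ref{le:comp}(iii). For $Z_\pm$, take $k_i=|h_i^\pm|$. Each term of \eqref{eq:exp} is non-negative and involves at most four spins of the same sign. By Lemma \ref{le:comp}(ii), we may replace $\mu_B$ by the product of the $\mu_i$, at the cost of $\ka_1^4$. Then $a\leq\Sigma$ and $d^2\leq\Sigma\sum_B\mu_i(I_0^c)\lesssim\Sigma$. This proves the claim. Consequently, there is $1\leq\ka_2\lesssim1$ such that for every event $E$,
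\begin{equation}\label{in:WE}
\|W\one_E\|^2\leq\bigl(3+\ka_2\sqrt{\mu(E)}\bigr)\Sigma .
\end{equation}

By Lemma \ref{le:weak} and Markov's inequality, there is $t\lesssim\cE_\mu(f)^{1/2}$ such that $E:=\{|f-c|>t\}$ has probability at most $\min(1/2,\ka_2^{-2})$. Chebyshev's inequality then gives $|c-\E_\mu(f)|\leq t+2\Var_\mu(f)^{1/2}$, and so $\|f-c\|\leq t+3\Var_\mu(f)^{1/2}$. Using \eqref{in:WE} for $E$ and for the whole space, we get
\begin{align*}
\Sigma=\E_\mu((f-c)W)&\leq t\,\|W\|+\|f-c\|\,\|W\one_E\|\\
&\leq\Bigl(t\sqrt{3+\ka_2}+2t+6\Var_\mu(f)^{1/2}\Bigr)\sqrt\Sigma .
\end{align*}
Dividing by $\sqrt\Sigma$ and squaring gives the required bound.
\end{proof}

\begin{proof}[Proof of Lemma \ref{le:weak}]
We construct a probability density $R$ with respect to $\mu$ such that $R\mu$ is a Lipschitz image of a product measure. We then show that
\begin{equation}\label{in:R}
\E_\mu(R^2)\lesssim1,\qquad\E_\mu(R^{-1/2})\lesssim1 .
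\end{equation}

\emph{Step 1: tilted measures.}
Let $m_i^\la(u):=e^{\la u-\La_i(\la)}m_i(u)$ be the normalised tilts of $m_i$, let $\Pi_i^\la$ be their distribution functions, and let $\La:=\sum_i\La_i$. Since $m_i$ is centred, $\La_i\geq0$ and $\La_i'(\la)$ has the sign of $\la$. Define
\begin{align*}
\eta_i^\la(u)&:=\frac1{m_i^\la(u)}\iint_{y<u<z}m_i^\la(y)m_i^\la(z)\,dy\,dz=\frac{\Pi_i^\la(u)(1-\Pi_i^\la(u))}{m_i^\la(u)},\\
\tau_i^\la(u)&:=\frac1{m_i^\la(u)}\iint_{y<u<z}(z-y)\,m_i^\la(y)m_i^\la(z)\,dy\,dz=-\frac{\partial_\la\Pi_i^\la(u)}{m_i^\la(u)} .
\end{align*}
Thus $\tau_i^\la$ is the Stein kernel of $m_i^\la$. Substitute $y=\min(u,v)-a$ and $z=\max(u,v)+a$, with $v\in\dR$ and $a>0$. The Jacobian is $1$ and $y+z=u+v$. The ratio $\theta:=m_i(y)m_i(z)/(m_i(u)m_i(v))$ is therefore unchanged by tilting, and
\begin{equation}\label{eq:theta}
\eta_i^\la(u)=\int m_i^\la(v)\int_0^\infty\theta\,da\,dv,\qquad
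\tau_i^\la(u)=\int m_i^\la(v)\int_0^\infty(|u-v|+2a)\,\theta\,da\,dv .
\end{equation}
Moreover $\theta\leq e^{2b-\Delta}$, where
\begin{equation}\label{eq:Delta}
\Delta:=U_i(y)+U_i(z)-U_i(u)-U_i(v)=\int_y^z\min(t-y,z-t,a)\,U_i''(t)\,dt .
\end{equation}
In particular $\Delta\geq\rho_i\,a(a+|u-v|)$. Also, $\theta\leq e^{2b}$ implies $(\int\theta\,da)^2\leq e^{2b}\int2a\theta\,da$. By \eqref{eq:theta} and Jensen's inequality, these two facts yield
\begin{equation}\label{in:tau}
\tau_i^\la\leq e^{2b}/\rho_i,\qquad(\eta_i^\la)^2\leq e^{2b}\,\tau_i^\la .
\end{equation}

\emph{Step 2: parametrisation by quantiles.}
For $q\in(0,1)^n$, the quantile $(\Pi_i^\la)^{-1}(q_i)$ increases strictly from $-\infty$ to $+\infty$ with $\la$. There is thus a unique $\la$ for which these $n$ quantiles sum to zero. In other words,
$$
(x,\la)\longmapsto q:=\bigl(\Pi_i^\la(x_i)\bigr)_{1\leq i\leq n}
$$
is a bijection from $\dH_0\times\dR$ onto $(0,1)^n$. We have $dq_i=m_i^\la(x_i)(dx_i-\tau_i^\la(x_i)\,d\la)$ and $\sum dx_i=0$. With $T^\la(x):=\sum_i\tau_i^\la(x_i)>0$, the absolute value of the Jacobian is
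$$
T^\la(x)\prod_im_i^\la(x_i)=e^{-\La(\la)}\,T^\la(x)\prod_im_i(x_i).
$$
The map is therefore a diffeomorphism. If $q$ is uniform on $(0,1)^n$, then $x(q)$ has law $R\mu$, where
$$
R(x):=G(0)\int_\dR e^{-\La(\la)}\,T^\la(x)\,d\la .
$$
Inverting the differential, we find for $\vphi(q):=f(x(q))$ that
$$
q_i(1-q_i)\,\partial_i\vphi=\eta_i^\la(x_i)(\partial_if-\bar c),\qquad\text{where}\quad\bar c:=\sum_j\tau_j^\la(x_j)\,\partial_jf\big/T^\la(x).
$$
The number $\bar c$ minimises $c\mapsto\sum_i\tau_i^\la(x_i)(\partial_if-c)^2$. Hence \eqref{in:tau} gives
$$\sum_iq_i^2(1-q_i)^2(\partial_i\vphi)^2\leq e^{4b}\,\Gamma(f).$$

By a theorem of Bobkov and Houdr\'e \cite{BH}, the Cheeger constant of any power of a probability measure on $\dR$ is at least $1/(2\sqrt6)$ times that of the measure. The logistic distribution has Cheeger constant $1/2$. In the variables $q$, this says that for a median $c$ of $\vphi$,
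$$
\int|\vphi-c|\,dq\leq4\sqrt6\int\Bigl(\sum_iq_i^2(1-q_i)^2(\partial_i\vphi)^2\Bigr)^{1/2}dq .
$$
Thus $\E_\mu(R|f-c|)\lesssim\E_\mu(R\,\Gamma(f)^{1/2})\leq\E_\mu(R^2)^{1/2}\cE_\mu(f)^{1/2}$. By H\"older's inequality,
$$
\E_\mu(|f-c|^{1/3})\leq\E_\mu(R|f-c|)^{1/3}\,\E_\mu(R^{-1/2})^{2/3},
$$
and it only remains to prove \eqref{in:R}.

\emph{Step 3: upper bound on $R$.}
We first note that, for every site $i$,
\begin{equation}\label{in:mui}
\mu_i(u)\lesssim(1+s_i/|u|)\,m_i(u).
\end{equation}
If $\{i\}$ is light, this follows from Lemma \ref{le:comp}(i). Otherwise $1/G(0)\lesssim s\leq\sqrt2s_i$ and $G_{\{i\}^c}(-u)\lesssim1/|u|$ by Lemma \ref{le:1d}, and we use \eqref{eq:marg}. In particular $\E_\mu(x_i^4)\lesssim s_i^4$.

Put $a':=(a-|u|)_+$. The weight of $U_i''(t)$ in \eqref{eq:Delta} is at least $(a-|t-u|)_+\geq(a'-|t|)_+$. Hence $\Delta\geq U_i(a')+U_i(-a')-2U_i(0)$, and Lemma \ref{le:1d} gives
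$$
\theta\leq e^{4b}\,\frac{m_i(a')m_i(-a')}{m_i(0)^2}\lesssim e^{-a'/(\ka s_i)} .
$$
Since $m_i^\la(v)\leq m_i(v)$ when $\la v\leq0$, we also have $\int|v|\,m_i^\la(v)\,dv\leq|\La_i'(\la)|+2s_i$. Inserting both bounds in \eqref{eq:theta}, we get
$$
\tau_i^\la(u)\lesssim(s_i+|u|)^2+(s_i+|u|)\,|\La_i'(\la)| .
$$
As $\sum_i|\La_i'|=|\La'|$, it follows that $T^\la(x)\lesssim(s+|x|)^2+(s+|x|)|\La'(\la)|$. Now $\int e^{-\La}|\La'|\,d\la=2$. By \eqref{in:G}, $G(0)\lesssim1/s$ and $e^{\La(\la)}=\int e^{\la u}G(u)\,du\gtrsim e^{|\la|r/2}$, so that $\int e^{-\La}d\la\lesssim1/s$. Therefore $R(x)\lesssim1+\sum_ix_i^2/s^2$. The triangle inequality in $L^2(\mu)$ gives the first part of \eqref{in:R}.

\emph{Step 4: lower bound on $R$.}
For $|\la|\leq1/(2\ka s)$, Lemma \ref{le:1d} gives $e^{\La_i(\la)}\leq e^{\La(\la)}\leq4\ka^2$. For such $\la$ we thus have $m_i^\la+m_i^{-\la}\gtrsim m_i$, and $\tau_i^\la+\tau_i^{-\la}\gtrsim\tau_i^0$ by \eqref{eq:theta}. Since $G(0)\gtrsim1/s$, we get $R\gtrsim T^0/s^2$. Write $\Pi:=\Pi_i^0(u)$ and $\xi_i(u):=\Pi(1-\Pi)$. By the definition of $\tau_i^0$,
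$$
m_i(u)\tau_i^0(u)=(1-\Pi)\int(u-y)_+m_i(y)\,dy+\Pi\int(z-u)_+m_i(z)\,dz\geq\frac{\xi_i(u)}{2\|m_i\|_\infty},
$$
because the two integrals are at least $\Pi^2/(2\|m_i\|_\infty)$ and $(1-\Pi)^2/(2\|m_i\|_\infty)$. Hence $\tau_i^0\gtrsim s_i^2\xi_i$, and by Jensen's inequality
$$
R(x)^{-1/2}\lesssim\sum_i\frac{s_i^2}{s^2}\,\xi_i(x_i)^{-1/2}.
$$
For $|u|\leq s_i/(2\ka)$ we have $\xi_i(u)\gtrsim1$ by Lemma \ref{le:1d}. Elsewhere $\mu_i\lesssim m_i$ by \eqref{in:mui}, and $\int\xi_i^{-1/2}m_i=\int_0^1(q(1-q))^{-1/2}dq=\pi$. This proves the second part of \eqref{in:R}.
\end{proof}

\section{Derivation of the Logarithmic Sobolev inequality}\label{se:ls}

Now that the Poincar\'e inequality is known, we can afford a defect $\delta>0$ in the Pinning Lemma. The required estimate is Lemma \ref{le:ent} below.

\begin{proof}[Proof of \eqref{in:ls}]
Let $\mu\in\cM_b$, $c:=\E_\mu(f)$ and $\tilde f:=f-c$. Lemmas \ref{le:ent} and \ref{le:pin}, followed by \eqref{in:p}, give
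\begin{equation}\label{in:def}
\Ent_\mu(\tilde f^2)\leq e^{9b}\bigl(2\cE_\mu(f)+\delta b\,\Var_\mu(f)\bigr)\lesssim\cE_\mu(f).
\end{equation}
Rothaus' lemma states that $\Ent_\mu(f^2)\leq\Ent_\mu(\tilde f^2)+2\Var_\mu(f)$. Thus $\Ent_\mu(f^2)\lesssim\cE_\mu(f)$, which proves \eqref{in:ls} when $b\geq1$.

For $b\leq1$ we have to remove a numerical factor, and we use the Pinning Lemma once more. Let $\Theta(t):=(1+t)\log(1+t)-t$ and $\Psi(t):=\Theta(|t|)$. The function $\Theta(t)/t^2$ decreases on $[-1,\infty)$, with values $1$, $1/2$ and $2\log2-1>1/3$ at $-1$, $0$ and $1$. It follows that $\Psi\leq\Theta\leq3\Psi$ on $[-1,\infty)$, that $\Psi(t)\leq t^2/2$ and, by convexity, that $\Psi(t+t')\leq2\Psi(t)+2\Psi(t')$.

Fix $i$ and a non-constant $f$. Let $h:=\E_\mu(\tilde f\,|\,x_i)$, $k:=\E_\mu(\tilde f^2\,|\,x_i)$, $v:=\Var_\mu(f)$ and $a:=c^2+v$. Then $\E_\mu(f^2\,|\,x_i)=a+2ch+(k-v)$, and
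\begin{align*}
\Ent_\mu\bigl(\E_\mu(f^2\,|\,x_i)\bigr)&=a\,\E_\mu\Theta\Bigl(\frac{2ch+k-v}a\Bigr)
\leq6a\,\E_\mu\Psi\Bigl(\frac{2ch}a\Bigr)+6a\,\E_\mu\Psi\Bigl(\frac{k-v}a\Bigr)\\
&\leq12\,\E_\mu(h^2)+6v\,\E_\mu\Psi\Bigl(\frac{k-v}v\Bigr)\leq12\,\Var_\mu(h)+6\,\Ent_\mu(k).
\end{align*}
We used that $a\Psi(t/a)$ is non-increasing in $a$. Summing over $i$, and using Lemmas \ref{le:var} and \ref{le:ent} together with \eqref{in:p} and \eqref{in:def}, we obtain
$$
\sum_i\Ent_\mu\bigl(\E_\mu(f^2\,|\,x_i)\bigr)\lesssim\cE_\mu(f).
$$
For $b\leq1$, this is \eqref{in:pinhyp} with $K=\delta=0$ and a universal $\alpha$. Lemma \ref{le:pin} gives the constant $2+\alpha b\leq2e^{\alpha b/2}$.
\end{proof}

\begin{lem}\label{le:ent}
There is $\delta\lesssim1$ such that, for every $\mu\in\cM_b$ and every bounded $g\geq0$,
$$
\sum_{i=1}^n\Ent_\mu\bigl(\E_\mu(g\,|\,x_i)\bigr)\leq9\,\Ent_\mu(g)+\delta\,\E_\mu(g).
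$$
\end{lem}

\begin{proof}[Proof of Lemma \ref{le:ent}]
By homogeneity, assume that $\nu:=g\mu$ is a probability measure. The $i$-th term is then $\KL(\nu_i|\mu_i)\leq\KL(\nu|\mu)=\Ent_\mu(g)$. By \eqref{eq:part}, it suffices to show that for a light set $B$,
\begin{equation}\label{in:goal}
\sum_{i\in B}\KL(\nu_i|\mu_i)\leq4\,\KL(\nu|\mu)+\delta'\qquad\text{with }\delta'\lesssim1 .
\end{equation}
Let $\ell_i:=\log(m_i/\mu_i)$, and $L_*:=\sum_{i\in B}(\ell_i\one_{I_*})(x_i)$ for $*\in\{0,+,-\}$. Then
$$
\sum_{i\in B}\KL(\nu_i|\mu_i)=\sum_{i\in B}\KL(\nu_i|m_i)+\E_\nu(L_0)+\E_\nu(L_+)+\E_\nu(L_-).
$$
Since $m_B$ is a product and $\mu_B\leq\ka_1m_B$, the first sum on the right is at most
$$
\KL(\nu_B|m_B)\leq\KL(\nu_B|\mu_B)+\log\ka_1\leq\KL(\nu|\mu)+\log\ka_1 .
$$
The entropy inequality gives $\E_\nu(L_*)\leq\KL(\nu|\mu)+\log\E_\mu(e^{L_*})$. It remains to see that the three logarithms are $\lesssim1$.

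For $L_0$, we compute
$$
\int e^{\ell_i\one_{I_0}}m_i=1+\int_{I_0}\Bigl(\frac{m_i}{\mu_i}-1\Bigr)m_i=1+\chi_i^2+\int_{I_0}(m_i-\mu_i)\leq1+\chi_i^2+\mu_i(I_0^c).
$$
By Lemma \ref{le:comp}(i) and (iii), it follows that $\E_\mu(e^{L_0})\leq\ka_1e^{\ka_1}$.

For $L_\pm$, we have $e^{L_\pm}\leq\prod_{i\in B}\bigl(1+(\one_{I_\pm}m_i/\mu_i)(x_i)\bigr)$. Expand the product. Each term involves spins of the same sign, so that Lemma \ref{le:comp}(ii) and (iii) give
$$
\E_\mu(e^{L_\pm})\leq\sum_{A\subset B}\,\prod_{i\in A}\ka_1m_i(I_\pm)\leq\exp\Bigl(\ka_1\sum_{i\in B}m_i(I_0^c)\Bigr)\leq e^{\ka_1^2}.
$$
This proves \eqref{in:goal}, and completes the proof of Theorem \ref{th:main}.
\end{proof}

\section{Proof of Corollary \ref{co:int}}\label{se:int}

We follow \cite{BB}. Write $J+\veps\,\mathrm{Id}=A^2$, with $A$ symmetric and $\|A\|^2\leq2\veps$. For $z\in\dR^n$, let $\mu^z$ be the measure \eqref{eq:mu} with potentials $V_i(u)-\veps u^2/2-(Az)_iu$, and let $Z(z)$ be its normalising constant. By Theorem \ref{th:main}, $\cP(\mu^z)\leq P$ and $\cL(\mu^z)\leq2P$, where $P:=e^{Cb}/(\rho-\veps)$.

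A Gaussian integration shows that $Q=\int\mu^z\,d\pi(z)$, where $\pi$ has density proportional to $e^{-|z|^2/2}Z(z)$. The Hessian of the potential of $\pi$ is $\mathrm{Id}-A\,\Cov_{\mu^z}(x,x)A\geq1-2\veps P>0$. Hence $\cL(\pi)\leq2/(1-2\veps P)$.

By Herbst's argument, centred linear forms of norm $1$ have Laplace transform at most $e^{Pt^2/2}$ under $\mu^z$. The entropy inequality then gives
$$
|\Cov_{\mu^z}(f^2,x)|^2\leq2P\,\E_{\mu^z}(f^2)\,\Ent_{\mu^z}(f^2)\leq4P^2\,\E_{\mu^z}(f^2)\,\E_{\mu^z}(|\nabla f|^2).
$$
Since $\nabla_z\E_{\mu^z}(f^2)=A\,\Cov_{\mu^z}(f^2,x)$, the function $\vphi(z):=\E_{\mu^z}(f^2)^{1/2}$ satisfies $|\nabla\vphi|^2\leq2\veps P^2\,\E_{\mu^z}(|\nabla f|^2)$. Therefore
$$
\Ent_Q(f^2)=\int\Ent_{\mu^z}(f^2)\,d\pi(z)+\Ent_\pi(\vphi^2)\leq\Bigl(2P+\frac{4\veps P^2}{1-2\veps P}\Bigr)\E_Q(|\nabla f|^2).
$$
The constant equals $2/(P^{-1}-2\veps)$, which is at most $2/(\rho e^{-Cb}-3\veps)$. \qed

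\begin{thebibliography}{AJKPV22}

\bibitem[ABC+00]{ABC}
C.~An\'e, S.~Blach\`ere, D.~Chafa\"{\i}, P.~Foug\`eres, I.~Gentil, F.~Malrieu, C.~Roberto, and G.~Scheffer, \emph{Sur les in\'egalit\'es de Sobolev logarithmiques}, Panoramas et Synth\`eses, vol.~10, Soc. Math. France, 2000.

\bibitem[AJKPV22]{AJKPV}
N.~Anari, V.~Jain, F.~Koehler, H.~T. Pham, and T.-D. Vuong, \emph{Entropic independence: optimal mixing of down-up random walks}, Proceedings of STOC 2022.

\bibitem[BB19]{BB}
R.~Bauerschmidt and T.~Bodineau, \emph{A very simple proof of the LSI for high temperature spin systems}, J. Funct. Anal. \textbf{276} (2019), 2582--2588.

\bibitem[BH97]{BH}
S.~G. Bobkov and C.~Houdr\'e, \emph{Isoperimetric constants for product probability measures}, Ann. Probab. \textbf{25} (1997), 184--205.

\bibitem[BM13]{BM}
F.~Barthe and E.~Milman, \emph{Transference principles for log-Sobolev and spectral-gap with applications to conservative spin systems}, Comm. Math. Phys. \textbf{323} (2013), 575--625.

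\bibitem[Cap03]{Cap}
P.~Caputo, \emph{Uniform Poincar\'e inequalities for unbounded conservative spin systems: the non-interacting case}, Stochastic Process. Appl. \textbf{106} (2003), 223--244.

\bibitem[CE22]{CE}
Y.~Chen and R.~Eldan, \emph{Localization schemes: a framework for proving mixing bounds for Markov chains}, Proceedings of FOCS 2022.

\bibitem[CFYZ21]{CFYZ}
X.~Chen, W.~Feng, Y.~Yin, and X.~Zhang, \emph{Rapid mixing of Glauber dynamics via spectral independence for all degrees}, Proceedings of FOCS 2021.

\bibitem[Cha03]{Cha}
D.~Chafa\"{\i}, \emph{Glauber versus Kawasaki for spectral gap and logarithmic Sobolev inequalities of some unbounded conservative spin systems}, Markov Process. Related Fields \textbf{9} (2003), 341--362; arXiv:math/0211108.

\bibitem[GOVW09]{GOVW}
N.~Grunewald, F.~Otto, C.~Villani, and M.~G. Westdickenberg, \emph{A two-scale approach to logarithmic Sobolev inequalities and the hydrodynamic limit}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{45} (2009), 302--351.

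\bibitem[KM20]{KM}
Y.~Kwon and G.~Menz, \emph{Uniform LSI for the canonical ensemble on the 1D-lattice with strong, finite-range interaction}, ESAIM Probab. Stat. \textbf{24} (2020), 341--373.

\bibitem[LPY02]{LPY}
C.~Landim, G.~Panizo, and H.-T. Yau, \emph{Spectral gap and logarithmic Sobolev inequality for unbounded conservative spin systems}, Ann. Inst. H. Poincar\'e Probab. Statist. \textbf{38} (2002), 739--777.

\bibitem[LT05]{LT}
B.~H. Lindqvist and G.~Taraldsen, \emph{Monte Carlo conditioning on a sufficient statistic}, Biometrika \textbf{92} (2005), 451--464.

\bibitem[LV07]{LV}
L.~Lov\'asz and S.~Vempala, \emph{The geometry of logconcave functions and sampling algorithms}, Random Structures Algorithms \textbf{30} (2007), 307--358.

\bibitem[LY93]{LY}
S.~L. Lu and H.-T. Yau, \emph{Spectral gap and logarithmic Sobolev inequality for Kawasaki and Glauber dynamics}, Comm. Math. Phys. \textbf{156} (1993), 399--433.

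\bibitem[Men11]{Men}
G.~Menz, \emph{LSI for Kawasaki dynamics with weak interaction}, Comm. Math. Phys. \textbf{307} (2011), 817--860.

\bibitem[MO13]{MO}
G.~Menz and F.~Otto, \emph{Uniform logarithmic Sobolev inequalities for conservative spin systems with super-quadratic single-site potential}, Ann. Probab. \textbf{41} (2013), 2182--2224.

\bibitem[Var93]{Var}
S.~R.~S. Varadhan, \emph{Nonlinear diffusion limit for a system with nearest neighbor interactions II}, Asymptotic problems in probability theory: stochastic models and diffusions on fractals, Pitman Res. Notes Math. Ser., vol.~283, Longman, 1993, pp.~75--128.

\end{thebibliography}
\end{document}
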